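\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{q}{Question}
\newcommand{\p}[1]{\medskip\noindent\textbf{#1}\ }
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\Max}{\operatorname{Max}}
\newcommand{\tH}{\widetilde H}
\newcommand{\tL}{\widetilde\Lambda}
\newcommand{\tN}{\widetilde N}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title{Braid groups, cablings, and branched coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge 9$. We show that every homomorphism of braid groups $B_n\to B_m$ with $m<3n(n-1)(n-2)$ is geometric: it is obtained by cabling from branched coverings and from homomorphisms with abelian image. The bound is sharp, even for injections. The earlier classification reached $m\le 2n$. For $n\ge 7$ we also give a structure theorem for $m<n!/120$, and we prove, for all $m$, that a homomorphism $B_n\to B_m$ is injective unless its image is cyclic. The main step is a rigidity theorem for commutator subgroups of braid groups of punctured disks. It builds on work of De Pool, Huxford, Minahan, and Schillewaert.
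\end{abstract}

\maketitle

\section{Introduction}

Let $D_n$ be a disk with $n$ punctures, thought of as marked points. We regard the \emph{braid group} as its mapping class group:
\[ B_n=\pi_0(\mathrm{Homeo}^+(D_n,\partial D_n)). \]
An arc $a$ joining two punctures determines a \emph{half-twist} $H_a$. We write $\sigma_1,\dots,\sigma_{n-1}$ for the standard half-twist generators, $z$ for the full twist generating the center, and $B_n'$ for the commutator subgroup. Collapsing $\partial D_n$ to one more puncture $\infty$ gives a sphere $\hat D_n$.

Two topological constructions produce homomorphisms to braid groups. The first is \emph{cabling}. Start with a homomorphism $\epsilon:G\to B_k$, choose a puncture in each $G$-orbit, and choose a homomorphism $\rho_i:G_i\to B_{m_i}$ on the stabilizer of the $i$th chosen puncture. Then replace each strand in the $i$th orbit by $m_i$ strands, braided according to $\rho_i$ (see Section~\ref{background}). The $\rho_i$ may themselves be cablings, and so on, down to single strands. We call the result an \emph{iterated cabling}, and the maps $\epsilon$ used along the way its \emph{pieces}. Each piece is defined on a finite index subgroup of $G$.

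The second is lifting. Let $\pi:\hat D_k\to\hat D_n$ be a branched covering which takes punctures to punctures and whose branch values are punctures. It may have degree one, and it may reverse orientation. For $G\le B_n$, a homomorphism $\epsilon:G\to B_k$ is \emph{induced by $\pi$} if, for each $g\in G$, there are homeomorphisms of the spheres representing $g$ and $\epsilon(g)$ with
\[ \pi\circ\epsilon(g)=g\circ\pi. \]
Forgetting strands is an example. For another, let $G$ fix a puncture placed at $0\in\mathbb C$, and take all $d$th roots of the other strands.

We call a homomorphism $B_n\to B_m$ \emph{geometric} if it is conjugate to an iterated cabling in which every piece has abelian image or is induced by a branched covering.

\begin{mthm}\label{main1}
Let $n\ge 9$. If
\[ m<3n(n-1)(n-2), \]
then every homomorphism $B_n\to B_m$ is geometric, and the coverings can be taken topologically equivalent to the maps $w\mapsto w^d$. For every $m\ge 3n(n-1)(n-2)$ there is an injective homomorphism $B_n\to B_m$ which is not geometric.
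\end{mthm}

Bell and Margalit determined the injections of $B_n$ into $B_n$ and $B_{n+1}$, and asked whether all injections $B_n\to B_m$ are geometric \cite{BM}. Their proposed definition uses only embeddings of disks and constant terms. Ours is more permissive, and with it Main Theorem~\ref{main1} says for exactly which $m$ the answer is yes.

Lin treated all homomorphisms with $m<n$ \cite{Lin}, and Castel those with $n\ge6$ and $m\le n+1$ \cite{Ca}. The widest classification known to us is that of Chen, Kordek, and Margalit, for $n\ge5$ and $m\le 2n$ \cite{CKM}. Recently De Pool, Huxford, Minahan, and Schillewaert classified the \emph{irreducible} homomorphisms $B_n\to B_m$, those whose image preserves no multicurve, for $n\ge 5$ and all $m$ \cite{DHMS}. They leave the reducible ones as an open problem.

In a quadratic range the answer is a single formula. For $\beta\in B_w$, define $\kappa_\beta:B_n\to B_{nw}$ as follows: to obtain $\kappa_\beta(\sigma_i)$, replace each strand of $\sigma_i$ by $w$ parallel strands and insert $\beta$ in the $i$th cable before the crossing. We allow $w=1$.

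\begin{thm}\label{quad}
Let $n\ge7$ and $m<n(n-1)$. Every homomorphism $B_n\to B_m$ is conjugate to one of the form
\[ \sigma_i\mapsto\kappa(\sigma_i)\,\theta. \]
Here $\kappa$ is a (possibly empty) product of maps $\kappa_\beta$ and mirror images of such maps, placed on disjoint blocks of strands, and $\theta$ centralizes $\kappa(B_n)$.
\end{thm}

With no bound on $m$, we find that the injectivity assumed in \cite{BM} excludes only the obvious maps.

\begin{thm}\label{inj}
Let $n\ge7$. For every $m$, a homomorphism $B_n\to B_m$ either is injective or has cyclic image.
\end{thm}

To describe what happens past the cubic bound, divide the punctures of $D_n$ into a set $Q$ of size $q$ and a set $P$ of size $p=n-q$. Let $B_{n,Q}$ be the group of braids fixing each point of $Q$. A \emph{$P$-arc} is an arc with both ends in $P$, and we set
\[ K_Q=\langle\, H_aH_b^{-1} : a,b\text{ are $P$-arcs}\,\rangle\ \trianglelefteq\ B_{n,Q}. \]
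For $p\ge6$ we will check that $K_Q$ is the commutator subgroup of the $p$-strand braid group of a $q$-punctured disk. So $K_\emptyset=B_n'$, and $B_{n,Q}/K_Q$ maps onto the pure braid group $PB_q$ with abelian kernel.

\begin{mthm}\label{main2}
Let $n\ge7$ and $m<n!/120$. Every homomorphism $B_n\to B_m$ is conjugate to an iterated cabling with the following property. For each piece $\epsilon:G\to B_k$ there is a set $Q$ of at most $n-6$ punctures with $K_Q\le G\le B_{n,Q}$, and $\epsilon$ either factors through $G/K_Q$ or is induced by a covering branched only over $Q\cup\{\infty\}$.
\end{mthm}

All of these results come from the next theorem.

\begin{mthm}\label{main3}
Let $p\ge7$ and $K_Q\le G\le B_{n,Q}$. For any $m$, an irreducible homomorphism $\rho:G\to B_m$ which is nontrivial on $K_Q$ is induced by a covering $\pi:\hat D_m\to\hat D_n$ branched only over $Q\cup\{\infty\}$. Each point of $\pi^{-1}(P)$ is a puncture of $D_m$, and for all $P$-arcs $a$ and $b$,
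\begin{equation}\label{liftformula}
\rho(H_aH_b^{-1})=H^\pi_a(H^\pi_b)^{-1},
\end{equation}
where $H_a^\pi$ is the lift of $H_a$ supported near $\pi^{-1}(a)$.
\end{mthm}

The case $G=B_n$ is the theorem of \cite{DHMS}. We do not reprove it independently, since its five-strand case is an input to our argument. For $G=B_n'$, homomorphisms had been classified for $m=n$ by Kordek--Margalit and Orevkov \cite{KM,Or}, and for $m\le 2n-5$ in \cite{CKM}. Coverings of degree greater than one appear only when $Q\neq\emptyset$. That coverings give homomorphisms is well known; see for instance \cite{ALS,GG}.

Several of our tools are borrowed. The plan of classifying homomorphisms recursively by cabling, and the use of a copy of a smaller braid group inside $B_n'$, are from \cite{CKM}. A maximality condition on curves also plays a central role in \cite{DHMS}. The overall strategy, first to recognize half-twists and then to build a map of surfaces, follows \cite{BM}, where it is credited to Ivanov and McCarthy.

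\p{Outline.} In Section~\ref{cubic} we deduce Main Theorem~\ref{main1} from Main Theorem~\ref{main2}. Section~\ref{background} treats cablings and supports, and states the results we quote. Section~\ref{generators} concerns the groups $K_Q$. Main Theorem~\ref{main3} is proved in Section~\ref{rigid}, in three steps:
\begin{itemize}
\item Step 1: on the largest disks of its support, $\rho(H_aH_b^{-1})$ consists of cabled half-twists.
\item Step 2: the cables are single strands.
\item Step 3: the resulting arcs fit together into a branched covering.
\end{itemize}
Section~\ref{factorial} proves Main Theorem~\ref{main2}, and Section~\ref{cors} proves Theorems~\ref{quad} and~\ref{inj}. Section~\ref{complex} contains a connectivity statement used in Sections~\ref{generators} and~\ref{rigid}. We end with some questions.

\section{The cubic range}\label{cubic}

Here we prove Main Theorem~\ref{main1}, taking Main Theorem~\ref{main2} for granted. A piece $G\to B_k$ of an iterated cabling $B_n\to B_m$ is repeated in $[B_n:G]$ disjoint disks, so
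\begin{equation}\label{count}
k\,[B_n:G]\le m.
\end{equation}

\begin{proof}[Proof of the first statement]
Since $n\ge9$, we have $3n(n-1)(n-2)\le n!/120$. Let $\epsilon:G\to B_k$ and $Q$ be as in Main Theorem~\ref{main2}. The index of $G$ is at least $n!/(n-q)!$.

If $q\ge3$, then $k\le 2$ by (\ref{count}), so $\epsilon$ has abelian image. If $q\le2$, then $G/K_Q$ is abelian by Lemma~\ref{K}(2) below. Thus $\epsilon$ has abelian image or is induced by a covering, of degree $d$ say.

For $q\le1$ this covering has at most two branch values. For $q=2$ we have $d(n-2)\le k<3(n-2)$, because the covering is supplied by Main Theorem~\ref{main3}. So $d\le2$, and again there are at most two branch values. In both cases the covering is equivalent to $w\mapsto w^d$.
\end{proof}

\begin{proof}[Proof of the second statement]
Let $G_j\le B_n$ fix each of the first $j$ punctures. For $j=0,1,2$, let $\epsilon_j:G_j\to B_{n-j}$ forget the first $j$ strands. This is transitive on punctures, with stabilizer $G_{j+1}$. The group $PB_3/\langle z\rangle$ is free on $\sigma_1^2$ and $\sigma_2^2$, so we may define
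\[ \epsilon_3:G_3\to PB_3\to PB_3/\langle z\rangle\to B_3,\qquad \sigma_1^2\mapsto\sigma_1\sigma_2^{-1},\quad \sigma_2^2\mapsto\sigma_1, \]
where the first map keeps only the first three strands. The braid $\sigma_1\sigma_2^{-1}$ is pseudo-Anosov, so $\epsilon_3$ has nonabelian image on every finite index subgroup.

The iterated cabling with pieces $\epsilon_0,\dots,\epsilon_3$ has $3n(n-1)(n-2)$ strands. Add trivial strands to obtain $\rho:B_n\to B_m$. It is injective because $\epsilon_0$ is. There is a disk $\Delta\subset D_m$ with three punctures on which $G_3$ acts by $\epsilon_3$.

Take any description of $\rho$ as an iterated cabling. Its cables, at all levels, form a finite invariant family of disks. A power of $\rho(\sigma_1^2)$ fixes each of these disks and is pseudo-Anosov on $\Delta$. Hence each of them with more than one puncture contains $\Delta$ or is disjoint from it \cite{BLM}.

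Let $E$ be the smallest one containing $\Delta$, allowing $E=D_m$. The three punctures of $\Delta$ are then among the cables immediately inside $E$. So the piece $\epsilon:G\to B_k$ belonging to $E$ has the following property: on $G\cap G_3$ it preserves a copy of $\Delta$ in $D_k$, and acts there by $\epsilon_3$. (Changing the chosen orbit representatives only conjugates a piece, in its source and target.)

In particular $\epsilon$ has nonabelian image, and it sends no nontrivial power of $\sigma_1$ to a multitwist. But every lift of a power of a Dehn twist through a branched covering has a power which is a multitwist. So $\epsilon$ is not induced by a covering, and $\rho$ is not geometric.
\end{proof}

\p{Remark.} Continuing with the forgetful maps, one finds any given homomorphism $PB_n\to B_k$ as a piece of an injection $B_n\to B_{k\cdot n!}$. A classification for all $m$ would therefore have to include all homomorphisms from pure braid groups to braid groups.

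\section{Background}\label{background}

Our general reference is \cite{FM}. Braids are composed as functions, and $\len:B_n\to\mathbb Z$ is the exponent sum.

\p{Curves, arcs, and disks.} We usually consider these up to isotopy. A curve in $D_m$ is \emph{nontrivial} if it surrounds at least $2$ and at most $m-1$ punctures. A \emph{multicurve} is a nonempty set of disjoint nontrivial curves. Arcs have two distinct ends. \emph{Disjoint} arcs have no end in common, and \emph{adjacent} arcs meet only in one common end.

The \emph{size} $|\Delta|$ of a disk $\Delta\subset D_m$ is the number of its punctures, which we assume positive. A disk of size one is identified with its puncture. The braids supported in $\Delta$ form a group $B(\Delta)\cong B_{|\Delta|}$.

\p{Cablings.} A \emph{cable system} in $D_m$ is a collection $\{\Delta_x\}$ of $k\ge2$ disjoint disks containing all the punctures. Collapsing these disks gives a copy of $D_k$, whose punctures are the indices $x$. The stabilizer of the system is a semidirect product of $\prod_x B(\Delta_x)$ with the subgroup of $B_k$ which respects the sizes. The latter is embedded by taking parallel strands, and acts by permuting the factors \cite[Section 3]{CKM}.

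A homomorphism $\rho:G\to B_m$ preserving the system therefore has the form
\[ \rho(g)=\epsilon(g)\cdot(c_x(g))_x,\qquad c_x(gh)=c_{h(x)}(g)\,c_x(h), \]
where $\epsilon:G\to B_k$ is a homomorphism, the \emph{exterior map}. On the stabilizer of $x$, the function $c_x$ is a homomorphism, the \emph{interior map}. It is obtained by forgetting the strands outside $\Delta_x$.

The first part of the next lemma is a form of Shapiro's lemma, and makes the definition of cabling precise.

\begin{lem}\label{cable}
\begin{enumerate}
\item Given $\epsilon:G\to B_k$, orbit representatives $x_i$, and homomorphisms $\rho_i$ from their stabilizers to braid groups, there is a homomorphism with these exterior and interior maps. It is unique up to conjugacy.
\item Every homomorphism $G\to B_m$ with $m\ge2$ preserves a cable system whose exterior map is irreducible.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $x$ in the orbit of $x_i$, choose $r_x\in G$ taking $x_i$ to $x$, with $r_{x_i}=1$. The functions $c_x(g)=\rho_i(r_{g(x)}^{-1}gr_x)$ obey the displayed rule. Given any other solution $c$, put $v_x=c_{x_i}(r_x)$. The rule gives
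\[ v_{g(x)}^{-1}\,c_x(g)\,v_x=\rho_i(r_{g(x)}^{-1}gr_x), \]
so $(v_x)_x$ conjugates one homomorphism to the other.

(2) The punctures form an invariant cable system. Take an invariant system with the fewest disks. If its exterior map preserved a multicurve, the outermost curves and the remaining cables would form an invariant system with fewer disks.
\end{proof}

By induction on $m$, every homomorphism to $B_m$ is conjugate to an iterated cabling with irreducible pieces.

\p{Supports.} For a collection $\cD$ of disjoint disks of size at least two, let $B(\cD)=\prod_{\Delta\in\cD}B(\Delta)$. These groups are the parabolic subgroups of $B_m$. We have $B(\cD)\le B(\cD')$ exactly when each disk of $\cD$ lies in a disk of $\cD'$.

\begin{thm}[Cumplido--Gebhardt--Gonz\'alez-Meneses--Wiest \cite{CGGW}]
An intersection of parabolic subgroups is parabolic. A parabolic subgroup which contains a nonzero power of $f$ contains $f$.
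\end{thm}

So for each $X\subset B_m$ there is a smallest $B(\cD)$ containing $X$. We call $\cD$ the \emph{support} of $X$, written $\supp X$. It satisfies
\[ \supp(fXf^{-1})=f(\supp X),\qquad \supp(f^j)=\supp(f)\quad(j\ne0). \]

\begin{fact}\label{full}
Let $X\le B_m$ and $\Delta\in\supp X$. If the projection $X\to B(\Delta)$ preserves a cable system in $\Delta$, then its exterior map is nontrivial.
\end{fact}

Indeed, otherwise $\Delta$ could be replaced in the support by smaller disks.

\begin{lem}\label{moved}
Suppose $f\in B_m$ permutes a collection of disjoint disks, and $f(\Delta)\neq\Delta$ for one of them. Then $\Delta$ and $f(\Delta)$ lie in a single disk of $\supp f$. In particular, that disk has size at least $2|\Delta|$.
\end{lem}

\begin{proof}
Some nonzero power of $f$ fixes $\Delta$, and so commutes with the Dehn twist about $\partial\Delta$. This twist therefore preserves $\supp f$. Hence $\partial\Delta$ is disjoint from the boundaries of the disks of $\supp f$ (this is automatic when $|\Delta|=1$). If $\Delta$ lay in none of these disks, then $\partial\Delta$ would lie outside all of them, and $f$ would fix it. So $\Delta$ lies in a disk of $\supp f$, and $f$ preserves that disk.
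\end{proof}

\p{Rigidity.} We quote two theorems about homomorphisms.

\begin{thm}[De Pool--Huxford--Minahan--Schillewaert {\cite[Theorem B]{DHMS}}]\label{dhms}
Let $n\ge5$ and $k\ge3$. If $\epsilon:B_n\to B_k$ is irreducible and has noncyclic image, then $k=n$, and $\epsilon$ agrees with an automorphism modulo the center.
\end{thm}

In this situation $\epsilon$ agrees exactly with the automorphism on $B_n'$. By Dyer and Grossman, the automorphism is induced by a homeomorphism of $D_n$, possibly orientation reversing \cite{DG}.

\begin{thm}[Lin \cite{Lin}]\label{lin}
If $p\ge5$ and $k<p$, then every homomorphism $B_p'\to B_k$ is trivial.
\end{thm}

This also follows from the classification of homomorphisms $B_p'\to B_p$ in \cite{KM,Or}.

\section{Generators}\label{generators}

Fix $P$ and $Q$ with $p\ge6$, and write $K=K_Q$. A \emph{$j$-disk} is a disk containing $j$ points of $P$ and none of $Q$. For a $5$-disk $c$ we put $K_c=B(c)'$. For disjoint $P$-arcs $a$ and $b$ we put $u_{ab}=H_aH_b^{-1}$.

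An embedded forest of $P$-arcs with at most five vertices lies in a $5$-disk, since it can be enlarged to a tree with five vertices.

\p{Coordinates.} Place $P=\{x_1,\dots,x_p\}$ from left to right on a horizontal line, and let $a_i$ be the segment from $x_i$ to $x_{i+1}$. Place $Q=\{y_1,\dots,y_q\}$ in ascending order directly above the midpoint of $a_2$. Let $b_j$ be the segment from $x_1$ to $y_j$, and let $T_j=H_{b_j}^2$.

Let $\Gamma$ be the kernel of the map $B_{n,Q}\to PB_q$ which forgets $P$. It is the braid group of the points $P$ in the complement of $Q$. A surface braid group is generated by the half-twists along a chain of arcs through its points, together with the pushes of the first point along loops. So $\Gamma$ is generated by the $H_{a_i}$ and the $T_j$. By the change of coordinates principle, $\Gamma$ is transitive on ordered pairs of disjoint $P$-arcs.

\begin{lem}\label{K}
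\begin{enumerate}
\item $K$ is generated by the groups $K_c$, and also by the elements $u_{ab}$.
\item $K=[\Gamma,\Gamma]$. If $q\le2$, then $B_{n,Q}/K$ is abelian.
\item If $p\ge7$, then $K$ is transitive on ordered pairs of disjoint $P$-arcs.
\item If $k<p$, then every homomorphism $K\to B_k$ is trivial.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Theorem~\ref{connected}, any two $P$-arcs are joined by a sequence of $P$-arcs in which consecutive terms lie in a common $5$-disk. So $H_aH_b^{-1}$ is a product of elements of the $K_c$. The second claim follows because $B_5'$ is the normal closure of $\sigma_1\sigma_3^{-1}$ in $B_5$.

(2) Half-twists about $P$-arcs are conjugate in $\Gamma$, so $K\le[\Gamma,\Gamma]$. In $\Gamma/K$ they all have the same image, which is therefore central. For $i\ne j$, one of the arcs $H_{a_1}^{\pm1}(b_i)$ is disjoint from $b_j$, so $T_i$ and $T_j$ commute in $\Gamma/K$. Thus $\Gamma/K$ is abelian. If $q\le2$, the image of $z$ generates $PB_q$, and so $B_{n,Q}=\Gamma\langle z\rangle$.

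(3) The group $\Gamma/K$ is generated by the images of $H_{a_1}$ and the $T_j$. These elements fix $a_{p-3}$ and $a_{p-1}$, so this pair has the same orbit under $K$ as under $\Gamma$.

(4) Each $5$-disk $c$ lies in a $p$-disk $C$, and $K_c\le B(C)'\le K$. Apply Theorem~\ref{lin} and (1).
\end{proof}

\p{A spine.} Let $e_0=a_2$. For $1\le j\le q$, let $e_j$ run straight from $x_2$ to a point just above $y_j$, and then straight to $x_3$. Let $\Lambda$ be the graph with vertex set $P$ and edges
\[ a_1,\quad e_0,\dots,e_q,\quad a_3,\dots,a_{p-1}. \]
Each face of $\Lambda$ in $\hat D_n$ is a disk containing exactly one point of $Q\cup\{\infty\}$.

Statements like the next one go back to Sergiescu for the disk \cite{Se}; see Qiu \cite{Qiu} for other surfaces. We include a proof.

\begin{lem}\label{spine}
The group $W$ generated by the half-twists about the edges of $\Lambda$ contains the half-twist about every $P$-arc.
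\end{lem}

\begin{proof}
It is enough to show that $W$ is normal in $\Gamma$. As $W$ contains the $H_{a_i}$, we need only conjugate by $T_j^{\pm1}$.

The arc $b_j$ crosses $e_j,\dots,e_q$. For $i\ge j$, let $e_i'$ be the arc which leaves $x_2$ underneath $a_1$, passes around $x_1$, and then runs above $b_j$ to rejoin $e_i$. It is one of the arcs $H_{a_1}^{\pm2}(e_i)$. So we may replace $e_j,\dots,e_q$ by $e_j',\dots,e_q'$ in the generating set of $W$. Now $T_j$ commutes with every generator except $H_{a_1}$.

The arcs $e_{j-1}$ and $e_j'$ bound a bigon which contains $a_1$ and $b_j$, and whose only interior punctures are $x_1$ and $y_j$. Hence $T_j^{\pm1}(a_1)$ is obtained by sliding the end $x_2$ of $a_1$ once around this bigon. Sliding the end along a side $e$ is the same as applying $H_e^{\pm1}$. So $T_j^{\pm1}(a_1)$ is in the $W$-orbit of $a_1$, and its half-twist is in $W$.
\end{proof}

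\section{Irreducible homomorphisms come from coverings}\label{rigid}

We now prove Main Theorem~\ref{main3}. Throughout, $p\ge7$, $K\le G\le B_{n,Q}$, and $\rho:G\to B_m$ is irreducible with $\rho(K)\ne1$.

\subsection{Cabled half-twists}

By Lemma~\ref{K}, the braids $\rho(u_{ab})$ are conjugate and nontrivial. Let $t\ge2$ be the largest size of a disk in $\supp\rho(u_{ab})$, and let $\Max(a,b)$ be the set of disks of size $t$ in this support. Then
\begin{equation}\label{maxeq}
\rho(g)\Max(a,b)=\Max(g(a),g(b))\qquad(g\in G).
\end{equation}

\begin{prop}\label{local}
Let $c$ be a $5$-disk, and let $\Delta\in\supp\rho(K_c)$ with $|\Delta|>t/2$. Then the map $K_c\to B(\Delta)$ given by $\rho$ preserves a cable system of five disks of equal size. Its exterior map is $g\mapsto\phi_\Delta\, g\,\phi_\Delta^{-1}$, for a homeomorphism $\phi_\Delta$ from $c$ to the collapsed disk.
\end{prop}

\begin{proof}
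Since $p\ge7$, there is a $P$-arc $e$ disjoint from $c$. Define
\[ \lambda:B(c)\to K,\qquad \lambda(g)=gH_e^{-\len(g)}. \]
This homomorphism is the identity on $K_c$, and its image normalizes $K_c$. So $\rho\lambda(B(c))$ permutes the disks of $\supp\rho(K_c)$.

The group $\rho\lambda(B(c))$ is generated by the braids $\rho(u_{ae})$ with $a\subset c$. Their supports contain no disk of size greater than $t$, so by Lemma~\ref{moved} they fix $\Delta$. Forgetting the strands outside $\Delta$, we obtain a homomorphism $B(c)\to B(\Delta)$ which extends the given map on $K_c$.

By Lemma~\ref{cable} it preserves a cable system with irreducible exterior map $\epsilon:B(c)\to B_k$. By Fact~\ref{full}, $\epsilon(K_c)\neq1$. So $\epsilon$ has noncyclic image, and $k\ge3$. Theorem~\ref{dhms} gives $k=5$ and provides $\phi_\Delta$. The five disks have equal size since $K_c$ permutes them transitively.
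\end{proof}

For such a $\Delta$ and a puncture $x$ of $c$, let $\Delta(x)$ be the cable corresponding to $\phi_\Delta(x)$. For an arc $a\subset c$, let $\Delta(a)$ be the disk which collapses to a regular neighborhood of $\phi_\Delta(a)$. It consists of two cables joined by a band, and has size $\frac25|\Delta|$. Distinct arcs give distinct disks.

Let $M(c)$ be the set of disks of size $5t/2$ in $\supp\rho(K_c)$.

\begin{prop}\label{big}
Every disk of $\supp\rho(K_c)$ has size at most $5t/2$. For disjoint arcs $a,b\subset c$,
\[ \Max(a,b)=\{\Delta(a),\Delta(b):\Delta\in M(c)\}. \]
\end{prop}

\begin{proof}
Let $f=\rho(u_{ab})$. Each disk of $\supp f$ lies in some $\Delta\in\supp\rho(K_c)$, and we may ignore those $\Delta$ with $|\Delta|\le t/2$.

For the others, Proposition~\ref{local} shows that the factor of $f$ in $B(\Delta)$ is supported in $\Delta(a)\cup\Delta(b)\cup\Delta(x)$, where $x$ is the fifth puncture of $c$. Also, $f$ exchanges the two cables in $\Delta(a)$. By Lemma~\ref{moved} they lie in one disk of $\supp f$, which can only be $\Delta(a)$. The same holds for $b$.

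So the disks of $\supp f$ in $\Delta$ are $\Delta(a)$, $\Delta(b)$, and possibly some smaller ones. Thus $\frac25|\Delta|\le t$, and $\Delta$ contributes to $\Max(a,b)$ exactly when equality holds.
\end{proof}

\subsection{The cables are single strands}

For an arc $a$ and a puncture $x$ in a $5$-disk $c$, set
\[ L(a)=\{\Delta(a):\Delta\in M(c)\},\qquad F(x)=\{\Delta(x):\Delta\in M(c)\}. \]
These sets are nonempty by Proposition~\ref{big}.

\begin{prop}\label{indep}
The sets $L(a)$ and $F(x)$ do not depend on $c$. For $g\in G$ we have $\rho(g)L(a)=L(g(a))$ and $\rho(g)F(x)=F(g(x))$.
\end{prop}

\begin{proof}
If $b$ and $b'$ are distinct arcs in $c$, both disjoint from $a$, then Proposition~\ref{big} gives
\[ L(a)=\Max(a,b)\cap\Max(a,b'). \]
The right side does not involve $c$. Such $b$ and $b'$ exist in any $4$-disk containing $a$. So two $5$-disks sharing a $4$-disk around $a$ give the same $L(a)$. By Theorem~\ref{connected}, all $5$-disks containing $a$ do. Equivariance follows from (\ref{maxeq}).

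Next let $a,a'\subset c$ be adjacent at $x$. The boundaries of $\Delta(a)$ and $\Delta(a')$ cross twice and are in minimal position, and the disks intersect in $\Delta(x)$. Disks coming from different members of $M(c)$ are disjoint. Minimal position is unique up to isotopy, so $F(x)$ is determined by $L(a)$ and $L(a')$. Any $4$-disk containing $x$ contains such $a$ and $a'$, and we conclude as before.
\end{proof}

\begin{prop}\label{ttwo}
We have $t=2$.
\end{prop}

\begin{proof}
Any two points of $P$ lie in a $5$-disk, so the disks in $\bigcup_{x\in P}F(x)$ are pairwise disjoint. They have size $t/2$, and $\rho(G)$ permutes them. If $t>2$, their boundaries form an invariant multicurve.
\end{proof}

\p{Lifts of arcs.} Disks in a support have size at least $2>t/2$. So by Propositions~\ref{local} and~\ref{big}, every disk of $\supp\rho(K_c)$ has size five and belongs to $M(c)$. The $\phi_\Delta$ are now disjoint embeddings of $c$ in $D_m$, and
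\begin{equation}\label{diag}
\rho(g)=\prod_{\Delta\in M(c)}\phi_\Delta\, g\,\phi_\Delta^{-1}\qquad(g\in K_c).
\end{equation}
The $F(x)$ are disjoint sets of punctures. We regard $L(a)$ as the set of disjoint arcs $\phi_\Delta(a)$, and call these the \emph{lifts} of $a$. If $a$ joins $x$ to $y$, its lifts match $F(x)$ bijectively with $F(y)$.

Give the lift $\tilde a=\phi_\Delta(a)$ the \emph{sign} $s(\tilde a)=1$ if $\phi_\Delta$ preserves orientation, and $s(\tilde a)=-1$ otherwise. For any $b\subset c$ disjoint from $a$, this is the exponent of $H_{\tilde a}$ in $\rho(u_{ab})$. As in Proposition~\ref{indep}, signs are therefore independent of $c$ and preserved by $\rho(G)$. Put
\[ \tH_a=\prod_{\tilde a\in L(a)}H_{\tilde a}^{s(\tilde a)}, \]
so that $\rho(g)\tH_a\rho(g)^{-1}=\tH_{g(a)}$ for $g\in G$.

\begin{prop}\label{htp}
For all $P$-arcs $a$ and $b$,
\[ \rho(H_aH_b^{-1})=\tH_a\tH_b^{-1}\qquad\text{and}\qquad \tH_{H_a(b)}=\tH_a\tH_b\tH_a^{-1}. \]
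\end{prop}

\begin{proof}
The first equation holds by (\ref{diag}) when $a$ and $b$ lie in a common $5$-disk. The general case follows by multiplying along a sequence of arcs, as in Lemma~\ref{K}(1). For the second, note that $g=H_aH_b^{-1}$ takes $b$ to $H_a(b)$, and conjugate $\tH_b$ by $\rho(g)$.
\end{proof}

\subsection{Branched covering}

We first lift the spine $\Lambda$. Some care is needed with the edges $e_i$. No two of them lie in a common $5$-disk, and their lifts can be isotopic, as happens when $\rho$ forgets a point of $Q$.

\begin{prop}\label{graph}
The lifts of the edges of $\Lambda$ can be drawn as an embedded graph $\tL$ covering $\Lambda$. The sign is constant on each component of $\tL$. At each vertex, the covering preserves or reverses the cyclic order of edges according to this sign.
\end{prop}

\begin{proof}
Give the punctured sphere $\hat D_m$ a complete hyperbolic metric of finite area, and represent lifts by geodesics. By (\ref{diag}), a configuration of arcs inside a $5$-disk lifts to disjoint homeomorphic copies of itself.

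Two edges of $\Lambda$ which are not both among the $e_i$ form a forest. So their lifts are distinct, do not cross, and have the same sign whenever they share an end. Comparing each $e_i$ with $a_1$ and with $a_3$, we see that all lifts at a given vertex have the same sign.

Now let $i\ne j$. Join $x_5$ to the interior of $e_j$ by a path avoiding $a_1\cup e_i\cup a_3$. Thickening the union of this path and $e_j$ gives a triangle with no interior punctures. Its sides are $e_j$, an arc $e'$ from $x_2$ to $x_5$, and an arc $e''$ from $x_3$ to $x_5$. It meets $a_1\cup e_i\cup a_3$ only in $x_2$ and $x_3$.

The triangle lies in a $5$-disk. So each lift $\tilde e_j$ is a side of an ideal triangle $\tau$ whose other sides are lifts $\tilde e'$ and $\tilde e''$. Each of $e',e''$ forms a forest with each of $a_1,e_i,a_3$. Hence no lift of $a_1$, $e_i$, or $a_3$ crosses or equals $\tilde e'$ or $\tilde e''$.

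If a lift of $e_i$ crossed $\tilde e_j$, it could not leave $\tau$, and would end at the opposite vertex. That vertex is in $F(x_5)$, so this is impossible. Thus no two lifts of edges of $\Lambda$ cross.

Consider the lifts $\tilde a_1,\tilde e_i,\tilde e_j,\tilde e'$ at a point of $F(x_2)$, and suppose $\tilde e_i\ne\tilde e_j$. The arcs $a_1,e_i,e'$ form a tree with four vertices, so their cyclic order lifts according to the sign. Neither $\tilde a_1$ nor $\tilde e_i$ enters the corner of $\tau$ between $\tilde e'$ and $\tilde e_j$, for it would then cross $\tilde e''$. So the cyclic order of $a_1,e_i,e_j$ also lifts according to the sign. The same argument applies to $a_3,e_i,e_j$ at points of $F(x_3)$.

It follows that at each of these vertices the lifts of $e_0,\dots,e_q$ occur in the required order, except that consecutive ones may coincide. Replace coinciding lifts by parallel copies, ordered as required at the end in $F(x_2)$. Parallel arcs occur in opposite rotational orders at their two ends, as do the $e_i$. So the order is also correct at the end in $F(x_3)$. All other vertices have valence at most two.
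\end{proof}

Let $N$ and $\tN$ be regular neighborhoods of $\Lambda$ and $\tL$. By Proposition~\ref{graph}, the covering of graphs extends to a covering $\pi:\tN\to N$, whose effect on orientation is given by the signs. The punctures in $\tN$ are exactly the points of $\pi^{-1}(P)$. The complement of $N$ consists of one disk around each point of $Q\cup\{\infty\}$. So every $P$-arc $a$ can be drawn in $N$, uniquely up to isotopy, and $H_a^\pi$ is defined.

\begin{prop}\label{agree}
For every $P$-arc $a$ we have $\tH_a=H_a^\pi$. In particular, the lifts of $a$ are the components of $\pi^{-1}(a)$, and (\ref{liftformula}) holds.
\end{prop}

\begin{proof}
The equality holds for the edges of $\Lambda$ by construction. The $H^\pi_a$ satisfy the same conjugation rule as the $\tH_a$ do in Proposition~\ref{htp}. So the set of arcs for which the equality holds is invariant under $H_e^{\pm1}$ for each edge $e$ of $\Lambda$. By Lemma~\ref{spine} these half-twists generate a group containing $K$, and $K$ is transitive on $P$-arcs.
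\end{proof}

\begin{prop}
The map $\pi$ extends to a covering $\hat D_m\to\hat D_n$, branched only over $Q\cup\{\infty\}$, which induces $\rho$.
\end{prop}

\begin{proof}
Let $\mathcal X$ be the set of nontrivial curves which are disjoint from all lifts of $P$-arcs. It is $\rho(G)$-invariant. The lifts lie in $\tN$ and include the edges of $\tL$, so $\mathcal X$ consists of the nontrivial curves which can be isotoped off $\tN$. The members of $\mathcal X$ which cross no other member are exactly the nontrivial curves of $\partial\tN$. Since $\rho$ is irreducible, there are no such curves.

Thus each curve of $\partial\tN$ bounds a disk in $\hat D_m$ with at most one puncture. Every component of $\tN$ has at least $p$ punctures, so none lies in such a disk. It follows that $\tN$ is connected and that these disks form its complement. Extend $\pi$ over each of them by coning, with the puncture as cone point if there is one. This gives a branched covering which takes punctures to punctures.

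Now let $g\in G$. Choose homeomorphisms of the spheres representing $g$ and $\rho(g)$, and call them $g$ and $f$. Let $\tL'=\pi^{-1}(g(\Lambda))$. By Propositions~\ref{indep} and~\ref{agree}, there is an isomorphism $\tL\to\tL'$ covering $g$, which agrees with $f$ on vertices and takes each edge $\tilde e$ to an edge isotopic to $f(\tilde e)$. The graph $\Lambda$ is a deformation retract of the complement of $Q\cup\{\infty\}$. So this isomorphism extends to a homeomorphism $\tilde g$ of the sphere with $\pi\tilde g=g\pi$. It preserves orientation because $g$ does.

The embeddings of $\tL$ given by $f$ and $\tilde g$ are isotopic edge by edge, and they induce the same cyclic orders. They are therefore ambient isotopic: both straighten to the same geodesics, and the cyclic orders determine the order of the parallel copies. So we may assume that $f=\tilde g$ on $\tL$.

Then $f$ and $\tilde g$ take each face of $\tL$ to the same face of $\tL'$. A face of either graph is a disk with exactly one point over $Q\cup\{\infty\}$, and this point is its only possible puncture. So $\tilde g$ agrees with $f$ on all punctures. By the Alexander trick, $\tilde g$ represents $\rho(g)$.
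\end{proof}

This completes the proof of Main Theorem~\ref{main3}.

\section{Proof of Main Theorem~\ref{main2}}\label{factorial}

Let $n\ge7$ and $m<n!/120$. By Lemma~\ref{cable}, we may write a given homomorphism $B_n\to B_m$ as an iterated cabling with irreducible pieces. We assign sets $Q$ to the pieces from the outside in, starting with $Q=\emptyset$ for the outermost piece.

Suppose that $\epsilon:G\to B_k$ is a piece with $K_Q\le G\le B_{n,Q}$ and $p\ge6$. We must show that $\epsilon$ is of one of the two stated types. We must also find a suitable set for the stabilizer $G_v$ of each puncture $v$ of $D_k$, since these stabilizers are the domains of the next pieces.

If $\epsilon(K_Q)=1$, then $\epsilon$ factors through $G/K_Q$. Also $K_Q\le G_v\le B_{n,Q}$, so we keep the same $Q$.

Suppose that $\epsilon(K_Q)\ne1$. If $p=6$, then (\ref{count}) gives $k\cdot n!/6!<n!/5!$. So $k<6$, contrary to Lemma~\ref{K}(4). Hence $p\ge7$, and $\epsilon$ is induced by a covering $\pi$ as in Main Theorem~\ref{main3}.

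If $\pi(v)\notin P$, then $K_Q$ fixes $v$ by (\ref{liftformula}), and we again keep $Q$. If $\pi(v)=x\in P$, then $G_v$ fixes $x$. Moreover (\ref{liftformula}) shows that $H_aH_b^{-1}$ fixes $v$ whenever $x$ is not an end of $a$ or $b$. Therefore
\[ K_{Q\cup\{x\}}\le G_v\le B_{n,Q\cup\{x\}}, \]
and $Q\cup\{x\}$ has at most $n-6$ points. This completes the induction. \qed

\section{Injectivity and the quadratic range}\label{cors}

A connected covering of the sphere with at most one branch value has degree one. So when $Q=\emptyset$, Main Theorem~\ref{main3}, Lemma~\ref{cable}(2), and Fact~\ref{full} give the following.

\begin{lem}\label{blocks}
Let $n\ge7$, let $\rho:B_n'\to B_m$ be a homomorphism, and let $\Delta\in\supp\rho(B_n')$. Then the projection $B_n'\to B(\Delta)$ preserves a system of $n$ cables of equal size, and its exterior map is induced by a homeomorphism of $D_n$.
\end{lem}

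\begin{proof}[Proof of Theorem~\ref{inj}]
If $\rho:B_n\to B_m$ has noncyclic image, then $\rho(B_n')\ne1$. By Lemma~\ref{blocks}, $\rho$ is injective on $B_n'$. A normal subgroup meeting $B_n'$ trivially is central, so $\ker\rho\le\langle z\rangle$.

Suppose $\rho(z^j)=1$ with $j\neq0$. Since $z=(\sigma_1\cdots\sigma_{n-1})^n$ and $B_m$ is torsion free, the noncentral element $\sigma_1\cdots\sigma_{n-1}$ is in the kernel. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quad}]
Let $\Delta\in\supp\rho(B_n')$. After conjugating, and possibly passing to the mirror image, we may assume that the exterior map in Lemma~\ref{blocks} is the inclusion $B_n'\to B_n$. The cables have size $w\le m/n<n-1$.

Let $x$ be the first puncture. The interior map at $x$ is defined on $B_n'\cap B_{n,\{x\}}$, and by Lemma~\ref{K}(4) it kills $K_{\{x\}}$. The group $B_{n,\{x\}}$ is generated by $\sigma_1^2,\sigma_2,\dots,\sigma_{n-1}$. Let $\ell$ be the total linking number of the first strand with the others, so that $\ell(\sigma_1^2)=1$ and $\ell(\sigma_i)=0$ for $i\ge2$.

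The abelian group $B_{n,\{x\}}/K_{\{x\}}$ is generated by $\sigma_1^2$ and $\sigma_2$, so $(\ell,\len)$ identifies it with $\mathbb Z^2$. Hence the interior map is $g\mapsto\beta^{\ell(g)}$ for some $\beta\in B_w$. The restriction of $\kappa_\beta$ to $B_n'$ has the same exterior and interior maps. Applying Lemma~\ref{cable}(1) in each $\Delta$, we may conjugate $\rho$ so that it agrees on $B_n'$ with a product $\kappa$ as in the statement.

It follows that $\theta=\kappa(\sigma_i)^{-1}\rho(\sigma_i)$ is independent of $i$ and centralizes $\kappa(B_n')$. Let $b\ne b'$ be arcs disjoint from an arc $a$. By Lemma~\ref{moved}, the support of $\kappa(u_{ab})$ has two disks in each block, one for $a$ and one for $b$. So $\kappa(H_a)$ is the product of the factors of $\kappa(u_{ab})$ in those disks which also belong to $\supp\kappa(u_{ab'})$. Conjugation by $\theta$ preserves this description, so $\theta$ commutes with $\kappa(H_a)$.
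\end{proof}

\section{The five-disk complex}\label{complex}

Let $O$ be the empty set, a point of $P$, or a $P$-arc. We define a graph $X(O)$ as follows.
\begin{description}
\item[Vertices] $5$-disks containing $O$.
\item[Edges] Pairs of $5$-disks which share a $4$-disk containing $O$.
\end{description}

\begin{thm}\label{connected}
If $p\ge6$, then $X(O)$ is connected.
\end{thm}

\begin{proof}
We use Putman's method \cite{Pu} and the coordinates of Section~\ref{generators}. We may assume that $O$ is $\emptyset$, $x_p$, or $a_{p-1}$. Let $c$ and $c^-$ be regular neighborhoods of $a_{p-4}\cup\dots\cup a_{p-1}$ and of $a_{p-3}\cup\dots\cup a_{p-1}$.

Let $\Gamma_O$ be the group of braids obtained by moving the points of $P-O$ in the complement of $Q\cup O$. An isotopy fixing $Q\cup O$ carries any $5$-disk containing $O$ onto $c$. We can then return the points of $P-O$ to their original positions, as a set, without crossing $\partial c$. So $\Gamma_O$ acts transitively on the vertices.

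As in Section~\ref{generators}, $\Gamma_O$ is generated by the $H_{a_i}$ with $a_i$ disjoint from $O$, the $T_j$, and the push of $x_1$ around $a_2\cup\dots\cup a_{p-1}$. Since $x_1\notin c$, all of these fix $c$ except $H_{a_{p-5}}$, which fixes $c^-$. Thus each generator and its inverse take $c$ to itself or to a neighbor. By induction on word length, the orbit of $c$ lies in one component.
\end{proof}

\section{Questions}

The hypothesis $p\ge7$ is needed in Proposition~\ref{local}, to place a copy of $B_5$ inside $K_Q$. As a result our theorems say nothing for $n=5,6$, where those of \cite{CKM} and \cite{DHMS} do apply.

\begin{q}
Does Main Theorem~\ref{main3} hold for $p=5$ and $p=6$?
\end{q}

A positive answer would extend Theorem~\ref{inj} to $n\ge5$. That theorem fails for $n=4$, because of the surjection $B_4\to B_3$.

Our use of supports depends on the distinguished puncture $\infty$ in the target.

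\begin{q}
Is there an analog of Main Theorem~\ref{main3} for homomorphisms to the full mapping class group of a punctured sphere?
\end{q}

\end{document}
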